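\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{condition}[thm]{Condition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\op}{\operatorname}
\newcommand{\ind}{\op{ind}}
\newcommand{\Sh}{\op{Sh}}
\newcommand{\Loc}{\op{Loc}}
\newcommand{\ms}{\op{SS}}
\newcommand{\msh}{\mu\mathrm{sh}}
\newcommand{\mhom}{\mu\mathrm{hom}}
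\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Positive scalar curvature on Lagrangians via microlocal sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a closed, stably parallelizable $n$-manifold. Suppose that $L$ has a monotone Lagrangian embedding in $\C^n$ with minimal Maslov number at least $3$, or a graded, exact Lagrangian immersion with no double point of positive action and index $2$. We prove that $L$ is inessential and that its Rosenberg index vanishes. If $n\geq5$ and $\pi_1(L)$ is torsion-free and satisfies the Farrell--Jones conjecture, we prove that $L$ carries a metric of positive scalar curvature. Thus the monotone case of Audin's conjecture extends from tori to all such manifolds without positive scalar curvature. As an application, we determine the orientable $3$-manifolds, and the $5$-manifolds of the above kind, that have an immersion satisfying the weak positivity condition of Alston and Bao.
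\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Floer theory for Lagrangian immersions goes back to Akaho \cite{Ak} and Akaho--Joyce \cite{AJ}. Alston and Bao \cite{AB1} showed that for graded, exact immersions it needs no virtual techniques, provided that every double point of positive action has index at least $3$. Under a stronger inequality they computed it in \cite{AB2} with the pearly trajectories of Oh \cite{Oh} and Biran--Cornea \cite{BC}, and bounded the number of double points from below. The embedded counterpart of their hypothesis is that a monotone Lagrangian has minimal Maslov number at least $3$. Both hypotheses concern the map, and one would like to know which manifolds can satisfy them.

For embeddings, this is the subject of Audin's conjecture \cite{Au} that a Lagrangian torus in $\C^n$ has minimal Maslov number $2$. It was proved for monotone tori by Buhovsky \cite{Bu} and for all tori by Cieliebak--Mohnke \cite{CM}. It was extended to aspherical manifolds by Fukaya and Irie \cite{Fuk,Ir} and, in the monotone case, by Damian \cite{Da}. Recent work of S.~Li \cite{SLi1,SLi2} obtains further constraints from the based loop space. These results use the homology of covers and loop spaces of $L$, so they do not see the smooth structure. Ekholm and Smith \cite{ES}, building on Abouzaid \cite{Ab}, do detect the smooth structure, for immersions with exactly one double point.

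In this paper we show that the two hypotheses have a consequence in Riemannian geometry. The clue is a numerical coincidence. An ambient surgery of codimension $k$ on a Legendrian creates a double point of index $k$ \cite{DR}, and surgeries of codimension $k\geq3$ preserve positive scalar curvature \cite{GL}. We prove that the absence of index $2$ leads to positive scalar curvature for Lagrangians that are not assumed to come from any surgery construction.

\subsection*{Setup}
We write $\C^n=T^*\R^n$ and $\lambda=\sum y_i\,dx_i$. Let $L$ be a closed, connected manifold of dimension $n\geq2$, with fundamental group $\Gamma$ and classifying map $c:L\to B\Gamma$. Let $\iota:L\to\C^n$ be a Lagrangian immersion with Maslov class $\mu\in H^1(L;\Z)$. The sign of $\mu$ is chosen so that $\mu$ and $\lambda$ are positive on the same orientation of a circle in $\C$.

An embedding $\iota$ is \emph{monotone} if $[\iota^*\lambda]=\kappa\mu\neq0$ with $\kappa>0$. Its \emph{minimal Maslov number} $N$ is the positive generator of the image of $\mu$.

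An immersion $\iota$ is \emph{graded and exact} if $\mu=0$ and $\iota^*\lambda=dt$ for a function $t:L\to\R$. We always assume such an immersion to be generic: its non-embedded points are transverse double points, and $t$ takes different values on the two branches. The double points of positive action form the set
\[
R^+=\{(p,q)\in L\times L\mid \iota(p)=\iota(q),\ t(q)>t(p)\}.
\]

\begin{defn}\label{def:index}
Let $(p,q)\in R^+$. After a small Hamiltonian isotopy, $t$ is given near $p$ and $q$ by functions $f_p$ and $f_q$ of $x$. Let $m$ be a Maslov potential, increasing by $1$ from the lower to the upper sheet at each cusp of the front. The \emph{index} of $(p,q)$ is
\[
\ind(p,q)=m(q)-m(p)+\text{Morse index of }(f_q-f_p).
\]
\end{defn}

This is the index used in \cite{AB1,AB2}, and it exceeds the degree of the corresponding Reeb chord \cite{EES} by $1$. The Whitney sphere has one double point, of index $n+1$.

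\begin{condition}[weak positivity \cite{AB1}]\label{cond:pos}
The immersion $\iota$ is graded and exact, and $\ind(p,q)\geq3$ for all $(p,q)\in R^+$.
\end{condition}

The strong positivity condition of \cite{AB2} implies this one. We need less.

\begin{condition}[no index two]\label{cond:two}
One of the following holds.
\begin{itemize}
\item[(E)] $\iota$ is a graded, exact immersion, and $\ind(p,q)\neq2$ for all $(p,q)\in R^+$.
\item[(M)] $\iota$ is a monotone embedding with $N\geq3$.
\end{itemize}
\end{condition}

\subsection*{Main results}
Part of the main theorem requires a hypothesis on the fundamental group. Let $K(\Z)$ be the algebraic $K$-theory spectrum of the integers.

\begin{condition}[assembly]\label{cond:ass}
The assembly map $A:H_n(B\Gamma;K(\Z))\to K_n(\Z[\Gamma])$ is injective.
\end{condition}

The Farrell--Jones conjecture predicts that $A$ is bijective for every torsion-free group. This is known for many groups, including the trivial group and all torsion-free hyperbolic and CAT(0) groups \cite{BLR,We}.

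\begin{thm}\label{thm:main}
Let $L$ be stably parallelizable, and suppose that there is a map $\iota:L\to\C^n$ satisfying Condition~\ref{cond:two}.
\begin{enumerate}
\item[(a)] $L$ is inessential, that is, $c_*[L]=0$ in $H_n(B\Gamma;\Z)$.
\item[(b)] For every spin structure, the Rosenberg index of $L$ vanishes in $KO_n(C^*\Gamma)$. In particular Hitchin's invariant $\alpha(L)$ vanishes.
\item[(c)] If $\Gamma$ satisfies Condition~\ref{cond:ass}, then $c_*[L]_{ko}=0$ in $ko_n(B\Gamma)$. If in addition $n\geq5$, then $L$ carries a metric of positive scalar curvature.
\end{enumerate}
\end{thm}

Here $C^*\Gamma$ is the maximal real group $C^*$-algebra. Part (a) is in the spirit of Damian's lifted Floer homology \cite{Da}. The main content is in (b) and (c), which depend on the smooth structure. In contrapositive form, the theorem is a statement of Audin type.

\begin{cor}\label{cor:audin}
Let $L$ be stably parallelizable. Suppose that $L$ is essential, or that it has non-zero Rosenberg index, or that $n\geq5$, Condition~\ref{cond:ass} holds and $L$ has no metric of positive scalar curvature. Then every monotone Lagrangian embedding of $L$ in $\C^n$ has minimal Maslov number $2$, and every graded, exact Lagrangian immersion of $L$ in $\C^n$ has a double point of positive action and index $2$.
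\end{cor}

In the opposite direction, ambient surgery gives the following.

\begin{thm}\label{thm:converse}
Let $n\geq5$. If $L$ bounds a compact, stably parallelizable manifold over which $c$ extends, then $L$ has an immersion satisfying Condition~\ref{cond:pos}.
\end{thm}

Framed bordism is rationally homology, so the hypothesis here and conclusion (a) above differ only by torsion. In two dimensions the gap closes completely.

\begin{cor}\label{cor:low}
\begin{enumerate}
\item A closed orientable $3$-manifold has an immersion satisfying Condition~\ref{cond:pos} if and only if it is $S^3$ or a connected sum of copies of $S^1\times S^2$.
\item Let $L$ be a stably parallelizable $5$-manifold whose fundamental group satisfies Condition~\ref{cond:ass}. Then $L$ has an immersion satisfying Condition~\ref{cond:pos} if and only if $L$ is spin null-bordant over $B\Gamma$.
\item Let $L$ be a stably parallelizable $5$-manifold, and let $\Gamma$ be the fundamental group of a closed nonpositively curved manifold of dimension at most $9$. Then $L$ has an immersion satisfying Condition~\ref{cond:pos} if and only if $L$ has a metric of positive scalar curvature.
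\end{enumerate}
\end{cor}

\begin{rmk}
A Lagrangian immersion in $\C^n$ trivializes $TL\oplus TL$, so stable parallelizability is only a $2$-primary restriction. We use it for orientability and in Proposition~\ref{prop:orient}. We do not know whether it can be weakened to the existence of a spin structure, or whether Condition~\ref{cond:ass} can be dropped from the last assertion of (c).
\end{rmk}

\subsection*{Guide to the rest of the paper}
We work with microlocal sheaves in place of holomorphic discs. Section~\ref{sec:sheaves} collects what we need from \cite{KS,Gu,NS,KL}.

In Section~\ref{sec:existence} we construct a compactly supported sheaf of $\Z[\Gamma]$-modules whose microlocalization is the universal local system on $L$. We separate the two copies of the Legendrian in Guillermou's doubling, and each chord that we cross contributes an obstruction in degree $2$. This follows the strategy of Guillermou \cite{Gu} for embedded exact Lagrangians. For immersions it is close to work of Asano--Ike \cite{AI}, Ike--Kuwagaki \cite{IK} and W.~Li \cite{WLi}.

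In Section~\ref{sec:K} we show that such a sheaf kills a fundamental class of $L$ in $K_n(\Z[\Gamma])$. The idea of lifting characteristic cycles to $K$-theory spectra is due to Beilinson \cite{Be}; compare also \cite{DWW}. The fundamental class that arises is twisted by the Gauss map of $\iota$. The key point is that this twist is harmless in real topological $K$-theory.

Section~\ref{sec:psc} proves Theorem~\ref{thm:main}, Section~\ref{sec:surgery} proves Theorem~\ref{thm:converse} and Corollary~\ref{cor:low}, and Section~\ref{sec:examples} contains examples.

\section{Microlocal sheaves}\label{sec:sheaves}

\subsection*{The Legendrian lift}
Let $L$ and $\iota$ be as in Theorem~\ref{thm:main}. In case (M), let $\kappa$ and $N$ be as above. In case (E), put $N=0$ and fix $\kappa>\max t-\min t$. In both cases $N$ is even, because $L$ is orientable.

For an integer $j\geq0$ let $\T_j=\R/j\kappa\Z$, so that $\T_0=\R$. A primitive $t:L\to\T_N$ of $\iota^*\lambda$ gives an embedded Legendrian
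\[
\Lambda=(\iota,t)(L)\subset T^*\R^n\times\T_N,\qquad \mu=[dt]/\kappa .
\]
Its image in $T^*\R^n\times\T_1$ is also embedded. We put $M=\R^n\times\T_N$, and view $T^*\R^n\times\T_N$ as the part $\{\tau>0\}$ of $S^*M$ by means of the covector $dt-\lambda$. Let $\rho:\Lambda\to M$ be the front projection, and let $T_a$ be translation by $a$ in the variable $t$. A number $a>0$ is a \emph{chord length} if $T_a\Lambda$ meets $\Lambda$. The chord lengths form a finite set in case (E), and are the positive multiples of $N\kappa$ in case (M).

After a generic Hamiltonian isotopy, which preserves Condition~\ref{cond:two}, the projection $\Lambda\to\R^n$ is finite-to-one. The rest of this section, and the definitions in Section~\ref{sec:K}, apply to any compact Legendrian in any $T^*\R^d\times\T_j$ with this finiteness property.

\subsection*{Twisted sheaves}
Let $\kk$ be $\Z$ or $\Z[\Gamma]$. Sheaves take values in the unbounded derived $\infty$-category of $\kk$-modules. We twist them to compensate for the Maslov class. For $j>0$, a \emph{sheaf on an open set $U\subset\R^d\times\T_j$} means a sheaf $F$ on the preimage of $U$ in $\R^d\times\R$, together with an isomorphism $T_{j\kappa}F\cong F[j]$. For $j=0$ there is no twist. Twisted sheaves pull back from $\T_1$ to $\T_j$, and locally they are ordinary sheaves.

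We write $\ms(F)\subset S^*U$ for the microsupport at infinity, $\Sh_\Lambda(U)$ for the sheaves with $\ms(F)\subset\Lambda$, and $\Loc(U)$ for the locally constant sheaves. Let $\msh_\Lambda$ be the sheaf of categories of microsheaves on $\Lambda$, and $m_\Lambda$ the microlocalization functor. Morphisms in $\msh_\Lambda$ are computed by $\mhom$. A superscript $c$ means that all stalks and microstalks are perfect.

We use the following four facts. They are local on $M$, or are proved by gluing functorial local models, so the twist does not affect them. They pass from $\Z$ to $\Z[\Gamma]$ by taking module objects.

\smallskip
\noindent\textbf{(F1)} \cite[\S7.5]{KS}, \cite[Part 10]{Gu}. The sheaf $\msh_\Lambda$ is locally equivalent to the sheaf of local systems on $\Lambda$. Call an object \emph{simple} if $\kk=\Z$ and its microstalks are shifts of $\Z$. The degree of the microstalk of a simple object is a Maslov potential, and it increases by $\mu(\gamma)$ along a loop $\gamma$. If $\mu=[dt]/\kappa$, this increase is exactly the one that the twist prescribes. The remaining obstruction to a global simple object then lies in $H^2(\Lambda;\Z_2)$.

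\smallskip
\noindent\textbf{(F2)} \cite[\S7.1]{NS}, \cite[Lemma 10.2.5]{Gu}. For $z\in M$, microlocalization induces an equivalence of categories of germs
\[
\Sh_{\Lambda,z}/\Loc_z\simeq\prod_{p\in\rho^{-1}(z)}\msh_{\Lambda,p}.
\]

\smallskip
\noindent\textbf{(F3)} \cite[Part 11]{Gu}, \cite[\S4]{KL}. Let $\star$ be convolution in $t$. If $\ms(F)$ and $\ms(G)$ lie in $\{\tau>0\}$, then $F\star\Z_{[0,a)}$ is the fiber of the canonical map $F\to T_aF$, and microlocalization gives an isomorphism
\[
\colim_{a\to0^+}\sHom(F\star\Z_{[0,a)},G)\cong \dot\pi_*\mhom(F,G),
\]
where $\dot\pi:S^*M\to M$ is the projection. This is a form of Sato's triangle.

\smallskip
\noindent\textbf{(F4)} (Doubling) \cite[Part 11]{Gu}, \cite[\S7]{NS}, \cite[\S4]{KL}. For $\cE\in\msh_\Lambda(\Lambda)$ there are $\epsilon_0>0$ and a direct system $(W_a)_{0<a\leq\epsilon_0}$ of sheaves on $M$, supported in the compact set swept out by the fronts of $T_a\Lambda$, $0\leq a\leq\epsilon_0$, with the following properties.
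\begin{itemize}
\item $\ms(W_a)\subset\Lambda\sqcup T_a\Lambda$. The microlocalization of $W_a$ is $\cE$ along $\Lambda$, compatibly with the system, and is $T_a\cE[-1]$ along $T_a\Lambda$.
\item Locally on $M$, the system is $(F\star\Z_{[0,a)})_a$, where $F$ is a local representative of $\cE$ with $\ms(F)\subset\Lambda$.
\end{itemize}
In particular $W_b=\colim_{a<b}W_a$.

\subsection*{Stalks}
\begin{lemma}\label{lem:stalks}
Let $F\in\Sh_\Lambda(U)$.
\begin{enumerate}
\item Each $z\in U$ has a basis of neighborhoods $U_r$, independent of $F$, such that $F(U_r)\cong F_z$.
\item Suppose that $U$ is connected and $F$ has perfect microstalks. If one stalk of $F$ is perfect, then all are.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $z=(x_0,t_0)$, choose $C>\max_\Lambda|y|$, and put
\[
U_r=\{|t-t_0|+C|x-x_0|<r\}.
\]
Away from the two vertices $(x_0,t_0\pm r)$, the conormals of $\partial U_r$ have slope at least $C$, so they miss $\Lambda$. The vertical line through $z$ meets the front in finitely many points, so the vertices are off the front for all small $r>0$. Now apply the non-characteristic deformation lemma \cite[Proposition 2.7.2]{KS}.

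(2) On a vertical line, $F$ is locally constant outside a finite set and has microsupport in $\{\tau>0\}$. So each stalk equals the stalk at a point slightly above it, which is off the front. Two points off the front are joined by a path transverse to $\rho$. Along such a path the stalk changes finitely many times, each time by a finite sum of shifted microstalks.
\end{proof}

\begin{cor}\label{cor:split}
For every $z\in M$, the sequence
\[
\Loc^c_z\longrightarrow\Sh^c_{\Lambda,z}\longrightarrow\prod_{p\in\rho^{-1}(z)}\msh^c_{\Lambda,p}
\]
comes from a semiorthogonal decomposition of the middle term.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:stalks}(1), the functor $F\mapsto F_z$ is right adjoint to the inclusion $\Loc_z\to\Sh_{\Lambda,z}$. So (F2) identifies the germs with $F_z=0$ with $\prod_p\msh_{\Lambda,p}$. By Lemma~\ref{lem:stalks}(2), this identification restricts to the perfect subcategories.
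\end{proof}

\section{Sheaves from the absence of index two}\label{sec:existence}

In this section $\cO$ is a simple object on $\Lambda$, $\cV$ is a local system of finitely generated free $\kk$-modules, and $\cE=\cO\otimes\cV$. A simple object will be supplied by Proposition~\ref{prop:orient}, whose proof does not use this section.

\begin{prop}\label{prop:exist}
Under Condition~\ref{cond:two} there is a compactly supported sheaf $F\in\Sh^c_\Lambda(M)$ with $m_\Lambda(F)\cong\cE$.
\end{prop}

The condition enters only through the following computation.

\begin{lemma}\label{lem:degree}
Let $a>0$. In case \textup{(E)}, the sheaf $\mhom(T_a\cE,\cE)$ has finite support and no cohomology in degree $2$. In case \textup{(M)}, it is concentrated in degrees $\geq3$.
\end{lemma}

\begin{proof}
The sheaf is supported on $T_a\Lambda\cap\Lambda$. In case (E), a point of this set is a pair $(p,q)\in R^+$ with $t(q)-t(p)=a$. Near it, $T_a\cE$ and $\cE$ are represented by
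\[
(\cV_p)_{\{t\geq f_p+a\}}[-m(p)]\qquad\text{and}\qquad(\cV_q)_{\{t\geq f_q\}}[-m(q)].
\]
Put $\phi=f_q-f_p-a$. By (F3), the stalk of $\mhom(\Z_{\{t\geq f_p+a\}},\Z_{\{t\geq f_q\}})$ is the local cohomology of the pair $(\R^n,\{\phi<0\})$ at the critical point of $\phi$. This is $\Z$, placed in degree equal to the Morse index. So the stalk of $\mhom(T_a\cE,\cE)$ is $\op{Hom}_\kk(\cV_p,\cV_q)$, placed in degree $\ind(p,q)\neq2$.

In case (M), the sheaf vanishes unless $a=jN\kappa$ with $j\geq1$. In that case $T_a\cE\cong\cE[jN]$, and we obtain the local system $\op{End}_\kk(\cV)$ in degree $jN\geq3$.
\end{proof}

Let $(W_a)$ be the doubling of $\cE$ from (F4). Choose $\epsilon>0$ smaller than $\epsilon_0$ and than every chord length, such that no multiple of $\epsilon$ is a chord length and $\epsilon/\kappa$ is irrational. For $s$ a positive multiple of $\epsilon$, call a compactly supported sheaf $G$ a \emph{double of width $s$} if $\ms(G)\subset\Lambda\sqcup T_s\Lambda$ and its microlocalizations along the two components are $\cE$ and $T_s\cE[-1]$. For example, $W_\epsilon$ is a double of width $\epsilon$.

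\begin{claim}\label{claim:extend}
If $G$ is a double of width $s$, there is a morphism $T_sW_\epsilon\to G[1]$ that is a microlocal isomorphism along $T_s\Lambda$.
\end{claim}

\begin{proof}
Put $P(b)=\op{Hom}(T_sW_b,G)$ for $0<b\leq\epsilon$. By (F3) and (F4), the map
\[
\colim_{b\to0^+}\sHom(T_sW_b,G)\longrightarrow\dot\pi_*\mhom(T_s\cE,G)
\]
is an isomorphism. All supports lie in a compact set, so global sections commute with this colimit. Hence the identity of $T_s\cE$ is induced by a class $\varphi_0\in H^1P(b_0)$ for some $b_0>0$. We extend $\varphi_0$ to $H^1P(\epsilon)$.

For $0<a<\epsilon$ let
\[
J_a=\colim_{b\to a^+}\sHom\bigl(T_s\op{Cone}(W_a\to W_b),G\bigr).
\]
Locally the cone is $(T_aF)\star\Z_{[0,b-a)}$, with $F$ a representative of $\cE$. So by (F3), $J_a$ is locally isomorphic to $\dot\pi_*\mhom(T_{s+a}\cE,G)$. Since $a$ is not a chord length, $T_{s+a}\Lambda$ misses $T_s\Lambda$, and we may replace $G$ by $\cE$ in this expression. Lemma~\ref{lem:degree} now gives $H^2(M;J_a)=0$. From the exact sequence
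\[
\colim_{b\to a^+}H^1P(b)\longrightarrow H^1P(a)\longrightarrow H^2(M;J_a)
\]
we see that every class in $H^1P(a)$ extends to some $b>a$.

Next, $W_b=\colim_{a<b}W_a$ gives $P(b)=\lim_{a<b}P(a)$. By the Milnor sequence, $H^1P(b)\to\lim_{a<b}H^1P(a)$ is onto. Zorn's lemma therefore gives a maximal extension of $\varphi_0$, and by the previous paragraph it is defined at $b=\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
Put $F_1=W_\epsilon$. Given a double $F_k$ of width $k\epsilon$, use Claim~\ref{claim:extend} to define $F_{k+1}$ by the triangle
\[
F_k\longrightarrow F_{k+1}\longrightarrow T_{k\epsilon}W_\epsilon\longrightarrow F_k[1].
\]
The Legendrians $\Lambda$, $T_{k\epsilon}\Lambda$ and $T_{(k+1)\epsilon}\Lambda$ are pairwise disjoint, and the last map is a microlocal isomorphism along the middle one. So $F_{k+1}$ is a double of width $(k+1)\epsilon$, and $F_k\to F_{k+1}$ is a microlocal isomorphism along $\Lambda$. Let $F=\colim F_k$. All the $F_k$, and hence $F$, vanish outside the preimage of a fixed ball in $\R^n$.

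In case (E), the cone of $F_k\to F$ is supported in $\{t\geq\min_L t+k\epsilon\}$. Thus $\ms(F)\subset\Lambda$ and $m_\Lambda(F)\cong\cE$. Above and below the front, $F$ is locally constant and vanishes for large $|x|$. So its support is compact.

In case (M), the support is compact because $\T_N$ is. For $k<l$, the cone of $F_k\to F_l$ has microsupport in $T_{k\epsilon}\Lambda\cup T_{l\epsilon}\Lambda$. Let $I\subset(0,N\kappa)$ be a closed interval of positive length. Infinitely many $k$ have $k\epsilon\in I$ modulo $N\kappa$, and we may compute the colimit along these. For such $k$, the cone of $F_k\to F$ has microsupport in the closed set $T_I\Lambda=\bigcup_{a\in I}T_a\Lambda$, which misses $\Lambda$. So $m_\Lambda(F)\cong\cE$ and $\ms(F)\subset\Lambda\cup T_I\Lambda$. Since $\iota$ is an embedding, disjoint intervals $I$ give disjoint sets $T_I\Lambda$. Hence $\ms(F)\subset\Lambda$.

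In both cases the stalks of $F$ are perfect by Lemma~\ref{lem:stalks}(2).
\end{proof}

\section{The fundamental class in algebraic $K$-theory}\label{sec:K}

\subsection*{The boundary map}
For open sets $U\subset M$, consider the exact functors
\[
\Loc^c(U)\longrightarrow\Sh^c_\Lambda(U)\longrightarrow\msh^c_\Lambda(\rho^{-1}U),
\]
whose composite is zero. Apply connective algebraic $K$-theory and sheafify. We obtain a sequence of sheaves of spectra on $M$,
\begin{equation}\label{eq:cofiber}
\cK_M\longrightarrow\cK_{\Sh}\longrightarrow\rho_*\cK_\Lambda ,
\end{equation}
where $\cK_\Lambda$ is the sheafification of $K(\msh^c_\Lambda)$ on $\Lambda$. The identification of the third term uses that $\rho$ is proper and finite-to-one. Both $\cK_M$ and $\cK_\Lambda$ are locally constant, with stalk $K(\kk)$. The sheaf $\cK_M$ is pulled back from $\T_N$, and its monodromy is induced by the shift $[N]$.

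Since $K$-theory commutes with filtered colimits, the stalks of \eqref{eq:cofiber} are the $K$-theories of the categories in Corollary~\ref{cor:split}. By additivity, \eqref{eq:cofiber} is a cofiber sequence. Let $\partial:\rho_*\cK_\Lambda\to\Sigma\cK_M$ be its boundary map. As $\rho_*=\rho_!$, it has an adjoint
\begin{equation}\label{eq:delta}
\delta:\cK_\Lambda\longrightarrow\rho^!\Sigma\cK_M\simeq S^{T\Lambda-n}\wedge\rho^*\cK_M .
\end{equation}
Here we have used the standard trivialization of $TM$. An object $\cE\in\msh^c_\Lambda(\Lambda)$ defines a section $[\cE]$ of $\cK_\Lambda$, and hence a section $\delta[\cE]$ of the right-hand side.

\begin{lemma}\label{lem:delta}
The map $\delta$ has the following properties.
\begin{enumerate}
\item It commutes with pullback by submersions that commute with the translations $T_a$. Over an open subset of $M$, it also commutes with restriction to an open and closed part of $\Lambda$.
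\item If $\cO$ is simple and $\cV$ is a local system of perfect $\kk$-modules, then $\delta[\cO\otimes\cV]=\delta[\cO]\cdot[\cV]$, where $[\cV]\in K(\kk)^0(\Lambda)$.
\item If $\cO$ is simple and $\Lambda$ is connected, then $\delta[\cO]$ has rank $\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pullback of sheaves induces a map between the sequences \eqref{eq:cofiber}. So does the inclusion $\Sh_{\Lambda_0}\subset\Sh_\Lambda$ for an open and closed part $\Lambda_0$. This gives (1).

Tensoring sheaves of $\Z$-modules with perfect $\kk$-modules pairs the sequence \eqref{eq:cofiber} for $\Z$ with the constant sheaf $K(\kk)$, into the sequence for $\kk$. This gives (2).

For (3), work near a point where $\Lambda\to\R^n$ is a local diffeomorphism. By (1) we may assume that the front is a single graph $\{t=f(x)\}$ and that $\cO$ is a shift of $\Z_{\{t\geq f\}}$. The rank of $\delta[\cO]$ is then the jump in the Euler characteristic of the stalk across the graph, which is $\pm1$.
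\end{proof}

An invertible local system of $K(\Z)$-modules on a circle is classified by its monodromy in $K_0(\Z)^\times=\{\pm1\}$. Since $N$ is even, $\cK_M$ for $\kk=\Z$ can be trivialized, and this trivializes it for $\kk=\Z[\Gamma]$ as well. If we also choose a stable framing of $L$, then \eqref{eq:delta} gives classes $\delta[\cE]\in K(\kk)^0(L)$. Let $[L]_{\rm fr}\in\pi_n^s(L_+)$ be the framed fundamental class.

\begin{prop}\label{prop:vanish}
If $F\in\Sh^c_\Lambda(M)$ has compact support, then
\[
\bigl\langle[L]_{\rm fr},\,\delta[m_\Lambda F]\bigr\rangle=0\in K_n(\kk).
\]
\end{prop}

\begin{proof}
The sheaf $F$ defines a compactly supported section of $\cK_{\Sh}$. So $\partial[m_\Lambda F]$ vanishes in $\pi_0\Gamma_c(M;\Sigma K(\kk))$. This class is the image of $\delta[m_\Lambda F]$ under the first map in
\[
\Gamma(\Lambda;\rho^!\Sigma K(\kk))\longrightarrow\Gamma_c(M;\Sigma K(\kk))\longrightarrow\Sigma^{-n}K(\kk),
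\]
where the second map is integration over the framed $(n+1)$-manifold $M$. The composite is integration over $L$, which by Atiyah duality is evaluation on $[L]_{\rm fr}$.
\end{proof}

\subsection*{The orientation}
The unit $\delta[\cO]\in K(\Z)^0(L)$ depends on the Gauss map of $\iota$, and we do not claim that it is trivial. We only need its image under the ring map $K(\Z)\to ko$ that sends a lattice to its real span.

\begin{prop}\label{prop:orient}
Let $L$ be stably parallelizable. There are a simple object $\cO$ on $\Lambda$, a stable framing of $L$ and a trivialization of $\cK_M$ such that the image of $u=\delta[\cO]$ in $ko^0(L)=KO^0(L)$ is $\pm[\ell]$, where $\ell$ is a real line bundle.
\end{prop}

We will pull $u$ back from a universal example, where it is controlled by the next lemma.

\begin{lemma}\label{lem:SU}
Let $k$ be odd, $X=\T_1\times SU(k)$, and let $v\in K(\Z)^0(X)$ have rank $1$. For even $N\geq0$, the image of $v$ in $KO^0(\T_N\times SU(k))$ is $1$.
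\end{lemma}

\begin{proof}
The groups $K_{4i}(\Z)$ are finite for $i>0$ \cite{Bo}. So $K(\Z)\to ko$ is rationally zero in positive degrees, and the image of $v-1$ in
\[
KO^0(X)=KO^0(SU(k))\oplus KO^{-1}(SU(k))
\]
is torsion.

Since $k$ is odd, no fundamental representation of $SU(k)$ is self-conjugate. By Seymour's theorem \cite[Theorem 5.6]{Se}, $KO^*(SU(k))$ is then the sum of a torsion-free group, coming from realification, and a free $KO^*(\mathrm{pt})$-module on generators of degree $0$. (These generators correspond to the $Sq^2$-homology of $SU(k)$, which is an exterior algebra on classes of degrees $8,16,\dots$.) Hence $KO^0(SU(k))$ is torsion-free, and the torsion in $KO^{-1}(SU(k))$ has exponent at most $2$. The covering $\T_N\to\T_1$ multiplies the second summand by $N$, and so kills this torsion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:orient}]
\emph{Step 1: factoring the Gauss map.}
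Take $k$ large and odd. Let $w\mapsto\ell_w$, $w\in\T_1$, be a loop of real lines in $\C$ with Maslov index $1$. These lines form the M\"obius bundle $\xi$ over $\T_1$. Define
\[
\Phi:X=\T_1\times SU(k)\to U(k)/O(k),\qquad\Phi(w,B)=B\cdot(\ell_w\oplus\R^{k-1}).
\]
The tautological bundle pulls back under $\Phi$ to $\xi\oplus\R^{k-1}$.

A stable framing of $L$ lifts the stabilized Gauss map of $\iota$ to a map $g:L\to U(k)$. Write $g=B\cdot\op{diag}(\det g,1,\dots,1)$ with $B:L\to SU(k)$. The family of lines $(\det g)\R$ represents $\mu=[dt]/\kappa$, so it is homotopic to $\ell_t$. Therefore the Gauss map is homotopic to $\Phi\circ f$, where $f$ is the composite
\begin{equation}\label{eq:f}
L\xrightarrow{\ (t,B)\ }\T_N\times SU(k)\longrightarrow X .
\end{equation}
Fix such a homotopy. It induces a stable isomorphism $TL\cong f^*\xi$.

\emph{Step 2: a universal Legendrian.}
Let $r:L'\to X$ be the sphere bundle of $\xi\oplus\R^j$ with $j\geq3$, and choose a section $\sigma$ of $r$. Write $\dim L'=n+d$, where $d>n$ because $k$ is large. The manifold $L'$ is closed, $H^2(L';\Z_2)=0$, and $TL'$ is stably $r^*\xi$. The map $\Phi\circ r$ and the projection $L'\to\T_1$ therefore define a formal Legendrian immersion of $L'$ in $T^*\R^{n+d}\times\T_1$.

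By immersion theory and general position, there is an embedding $L\times D^d\subset L'$ that is homotopic to $\sigma\circ f$ and induces the stable isomorphism of Step 1. On this subset, the formal Legendrian immersion is homotopic to a genuine Legendrian embedding, namely the product of the image of $\Lambda$ in $T^*\R^n\times\T_1$ with the zero section over $D^d$.

By the relative $h$-principle for Legendrian immersions \cite[\S16.1]{EM}, this product extends to a Legendrian immersion of $L'$ in the given formal class. Shrink $D^d$ and perturb generically outside $L\times D^d$. We obtain an embedded Legendrian
\[
\Lambda'\subset T^*\R^{n+d}\times\T_1
\]
with finite-to-one projection to $\R^{n+d}$. Let $M'=\R^{n+d}\times\T_1$, and let $t':\Lambda'\to\T_1$ be the last coordinate.

\emph{Step 3: the universal class.}
The Maslov class of $\Lambda'$ is $[dt']/\kappa$. So by (F1) there is a simple object $\cO'$ on $\Lambda'$. The target of the map $\delta'$ in \eqref{eq:delta} is the pullback under $t'$ of the invertible local system
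\[
\mathcal N=S^{\xi-1}\wedge\cK_{\T_1}
\]
of $K(\Z)$-modules, where $\cK_{\T_1}$ has monodromy induced by $[1]$. Both factors have monodromy $-1$, so $\mathcal N$ is trivial. Choose a trivialization. Then $u'=\delta'[\cO']$ is a class in $K(\Z)^0(L')$, and it has rank $\pm1$ by Lemma~\ref{lem:delta}(3).

\emph{Step 4: restriction to $L$.}
Let $D$ be the interior of $D^d$. Consider the projection $M\times D\to M$ and the local diffeomorphism $M\times D\to M'$. The pullback of $\Lambda$ under the first map is $\Lambda\times D$. It is an open part of the pullback of $\Lambda'$ under the second map, and it is closed there because $\Lambda$ is compact. Hence $\cO'$ restricts to the pullback of a simple object $\cO$ on $\Lambda$. By Lemma~\ref{lem:delta}(1), $\delta[\cO]$ is the restriction of $\delta'[\cO']$ to $L\times\{0\}$.

Since $N$ is even, both $\xi$ and $\cK_{\T_1}$ become trivial on $\T_N$. Choose trivializations. The first gives a stable framing of $L$, and the second trivializes $\cK_M$. Together they trivialize the pullback of $\mathcal N$ to $\T_N$. This trivialization differs from that of Step 3 by a unit $e\in K(\Z)^0(\T_N)$. Therefore
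\[
u=t^*e\cdot f^*\sigma^*u' .
\]
By \eqref{eq:f} and Lemma~\ref{lem:SU}, the second factor maps to $\pm1$ in $KO^0(L)$. Every unit of $KO^0(\T_N)$ is, up to sign, the class of a line bundle.
\end{proof}

\section{Positive scalar curvature}\label{sec:psc}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\cO$, the framing and $u$ from Proposition~\ref{prop:orient}. Let $\kk=\Z[\Gamma]$, and let $\cV$ be the local system of free $\kk$-modules of rank one given by the universal cover of $L$. Proposition~\ref{prop:exist} gives a compactly supported sheaf $F$ with $m_\Lambda F\cong\cO\otimes\cV$. By Proposition~\ref{prop:vanish} and Lemma~\ref{lem:delta}(2),
\begin{equation}\label{eq:key}
\bigl\langle[L]_{\rm fr},\,u\cdot[\cV]\bigr\rangle=0\in K_n(\Z[\Gamma]).
\end{equation}
The class $[\cV]$ is the pullback under $c$ of the tautological map $B\Gamma\to\Omega^\infty K(\Z[\Gamma])$, and the assembly map $A$ is the $K(\Z)$-linear extension of that map. So \eqref{eq:key} says that $A(\beta)=0$, where
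\[
\beta=c_*(u\cap[L]_{\rm fr})\in H_n(B\Gamma;K(\Z)).
\]

(a) Consider the Dennis trace, followed by evaluation of free loops at the base point:
\[
K_n(\Z[\Gamma])\longrightarrow HH_n(\Z[\Gamma])=H_n(\mathcal LB\Gamma;\Z)\longrightarrow H_n(B\Gamma;\Z).
\]
Its composite with $A$ is induced by the rank map $K(\Z)\to H\Z$. This sends $\beta$ to $\pm c_*[L]$, which therefore vanishes.

(b) The map from $K(\Z[\Gamma])$ to the topological $K$-theory of $C^*\Gamma$ is linear over $K(\Z)\to ko$. It sends $[\cV]$ to the class of the Mishchenko bundle. It therefore takes the left side of \eqref{eq:key}, up to sign, to the Rosenberg index of $L$ twisted by $\ell$, for the spin structure given by the framing. Twisting by a real line bundle, or changing the spin structure, changes the index by the automorphism $\gamma\mapsto\chi(\gamma)\gamma$ of $C^*\Gamma$, for a character $\chi:\Gamma\to\{\pm1\}$. So the index vanishes for every spin structure. The trivial representation sends it to $\alpha(L)$.

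(c) If $A$ is injective then $\beta=0$. We have $\ell=c^*\ell_0$ for a line bundle $\ell_0$ on $B\Gamma$, so the image of $\beta$ in $ko_n(B\Gamma)$ is $\pm[\ell_0]\cap c_*[L]_{ko}$. Since $[\ell_0]$ is a unit, $c_*[L]_{ko}=0$. Changing the spin structure caps this class with another such unit.

We now apply the theorem of Stolz and Jung \cite{St}, \cite[Theorem 4.11]{RS}; see \cite{Fue} for the part due to Jung. It states that a closed, connected spin manifold of dimension $n\geq5$ has a metric of positive scalar curvature if and only if its class in $ko_n(B\Gamma)$ lies in the subgroup represented by spin manifolds of positive scalar curvature. The zero class lies in this subgroup.
\end{proof}

Corollary~\ref{cor:audin} follows, since the minimal Maslov number of an orientable Lagrangian is even.

\section{Positive immersions via surgery}\label{sec:surgery}

The construction in this section is an application of the ambient surgery of Dimitroglou Rizell \cite{DR}, combined with the bordism argument of \cite{GL}.

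\begin{prop}\label{prop:handles}
Let $W$ be a compact, connected, parallelizable $(n+1)$-manifold with one $0$-handle and no handles of index greater than $n-2$. Then $\partial W$ has a graded, exact Lagrangian immersion in $\C^n$ with one double point for each handle. The double point of a $j$-handle has index $n+1-j\geq3$.
\end{prop}

\begin{proof}
Fix a parallelization of $W$, and let $W_i$ be the union of the first $i$ handles. We realize $W_i$ inductively as an exact Lagrangian filling of a Legendrian $\Lambda_i\subset\R^{2n+1}$. We require the resulting trivialization of $TW_i\otimes\C$ to be homotopic to the complexified parallelization. In particular the Maslov class vanishes. For $i=1$ we take the Whitney sphere and its disc filling.

Let the next handle be attached along a sphere $S\subset\Lambda_i$ of dimension $j-1$, with normal framing $(H,e_1,\dots,e_{n-j})$. The bundle $TS\oplus\R\cdot JH$ is isotropic and is identified with $TD^j|_S$, and the vectors $e_1,\dots,e_{n-j}$ form a Lagrangian frame of its symplectic normal bundle. These data give a unitary frame of the contact distribution along $S$, that is, a map $S\to U(n)$. Stably, this map compares the framing of the handle with the trivialization of $TW_i\otimes\C$. So the parallelization of the handle provides a null-homotopy, which destabilizes because $j<2n$.

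Since $j<n$, the $h$-principle for subcritical isotropic embeddings \cite[\S12.4]{EM} realizes this null-homotopy by an isotropic disc bounding $S$, with a Lagrangian normal frame. For dimension reasons, the interior of a generic such disc misses $\Lambda_i$, and there are no new Reeb chords ending on it. This is a surgery disc in the sense of \cite[\S4]{DR}.

Ambient surgery along the disc produces $\Lambda_{i+1}$ and an exact Lagrangian $j$-handle from $\Lambda_i$ to $\Lambda_{i+1}$. The chords of $\Lambda_{i+1}$ are those of $\Lambda_i$ together with one new chord of degree $n-j$ \cite[\S1.1.1]{DR}. The choice of null-homotopy preserves the inductive requirement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $L=\partial W$ as in the statement, with $W$ connected. Framed surgeries on finitely many circles in the interior make $\pi_1(W)\to\Gamma$ an isomorphism. The $\Z[\Gamma]$-module $\pi_2(W,L)$ is then finitely generated, and framed surgeries on $2$-spheres kill it.

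Since $\dim W\geq6$, the $2$-connected pair $(W,L)$ has a handle decomposition with no handles of index less than $3$ \cite{Wa}. The dual decomposition of $W$ has handles of index at most $n-2$, and we may cancel all but one of its $0$-handles. A connected, stably parallelizable manifold with boundary is parallelizable, so Proposition~\ref{prop:handles} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:low}]
(1) Orientable $3$-manifolds are parallelizable. If $L$ has such an immersion, it is inessential by Theorem~\ref{thm:main}(a). Each prime summand is then inessential, because $L$ maps onto it with degree one. An irreducible summand with infinite fundamental group is aspherical, and hence essential. A summand with finite fundamental group $G$ represents a generator of $H_3(G;\Z)\cong\Z/|G|$, so $G$ is trivial and the summand is $S^3$ by Perelman's theorem. Only summands $S^1\times S^2$ remain. For the converse, apply Proposition~\ref{prop:handles} to a $4$-dimensional $1$-handlebody.

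(2) We have $\Omega_5^{\rm spin}(B\Gamma)=ko_5(B\Gamma)$, so one direction is Theorem~\ref{thm:main}(c). For the other, perform the surgeries in the previous proof on a spin null-bordism $W$. The result has handles of index at most $3$. A spin bundle over a $3$-complex is trivial, so $W$ is parallelizable and Proposition~\ref{prop:handles} applies.

(3) Condition~\ref{cond:ass} holds by \cite{We}, so one direction is again Theorem~\ref{thm:main}(c). Conversely, suppose that $L$ has positive scalar curvature. Then its Rosenberg index vanishes \cite{RS}. The map $KO_5(B\Gamma)\to KO_5(C^*\Gamma)$ is injective by Kasparov's theorem \cite{Ka}. The cofiber of $ko\to KO$ has homotopy only in degrees $\leq-4$, and $\dim B\Gamma\leq9$, so $ko_5(B\Gamma)\to KO_5(B\Gamma)$ is injective too. Thus $L$ is spin null-bordant over $B\Gamma$, and (2) applies.
\end{proof}

\section{Examples}\label{sec:examples}

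\subsection*{Exotic spheres}
For every $n\geq9$ with $n\equiv1,2\pmod 8$ there is a homotopy $n$-sphere $\Sigma$ with $\alpha(\Sigma)\neq0$ \cite{Hi}. Homotopy spheres are stably parallelizable, and their Lagrangian immersions are automatically graded and exact. By Corollary~\ref{cor:audin}, every generic Lagrangian immersion of $\Sigma$ in $\C^n$ has a double point of positive action and index $2$. This holds however many double points the immersion has. In particular, no immersion of $\Sigma$ satisfies either positivity condition of \cite{AB1,AB2}. In contrast, every homotopy sphere of dimension at least $5$ that bounds a parallelizable manifold has a weakly positive immersion, by Theorem~\ref{thm:converse}.

\subsection*{Maslov numbers and smooth structures}
For even $n$, the submanifold
\[
P_n=\{e^{i\theta}v\mid\theta\in\R,\ v\in S^{n-1}\subset\R^n\}\cong S^1\times S^{n-1}
\]
is a monotone Lagrangian in $\C^n$ with minimal Maslov number $n$ \cite{Po}. Let $n\equiv2\pmod8$ with $n\geq10$, and let $\Sigma$ be as above. Then $P_n\#\Sigma$ is stably parallelizable and homeomorphic to $P_n$, and it has $\alpha\neq0$. So any monotone Lagrangian embedding of $P_n\#\Sigma$ in $\C^n$ has minimal Maslov number $2$.

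\subsection*{Large fundamental groups}
Condition~\ref{cond:two} allows very large fundamental groups. For $n\geq5$, every finitely presented group is the fundamental group of the boundary of a parallelizable $(n+1)$-dimensional $2$-handlebody. By Proposition~\ref{prop:handles}, this boundary has a weakly positive immersion.

For embeddings, let $Q^d$ be any closed, connected, stably parallelizable manifold, and let $r\geq4$ be even. By the $h$-principle, $Q$ has an exact isotropic embedding in $\C^{d+r}$ with trivialized symplectic normal bundle and vanishing Maslov class. As in \cite{ALP}, placing a small copy of $P_r$ in each normal fiber gives a Lagrangian $Q\times S^1\times S^{r-1}$. It is monotone, with minimal Maslov number $r$. In these products the positive scalar curvature is visible, since it comes from a small round sphere. Theorem~\ref{thm:main}(c) produces such a metric with no knowledge of how the Lagrangian was built.

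\end{document}
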